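\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\mim}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Keating--Snaith constant as a least pseudomoment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many Dirichlet polynomials represent $\zeta^k(1/2+it)$ for $T\le t\le 2T$, and their pseudomoments differ. We prove that, among smooth truncations which differ by multiples of long zeta sums, the least pseudomoment is given by the Keating--Snaith constant. A version of this holds unconditionally for every real $k>0$. We then show that the Keating--Snaith asymptotic formula for the $2k$th moment of $\zeta(s)$ follows from an upper bound alone: it suffices that the mean squares of certain long Dirichlet polynomials on $[T,2T]$ are at most an unspecified constant times their pseudomoments. For rational $k$, this implication does not use the Riemann hypothesis. Both results come from a rigidity theorem for quadratic forms on a scaling limit of the Hardy space of Dirichlet series.
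\end{abstract}

\maketitle

\section{Introduction}
Keating and Snaith \cite{KS} conjectured that, for every $k>0$,
\begin{equation}\label{eq:KS}
M_k(T):=\frac1T\int_T^{2T}|\zeta(1/2+it)|^{2k}\,dt\sim a_kg_k(\log T)^{k^2},
\end{equation}
where
\[a_k:=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{j=0}^\infty\frac{d_k(p^j)^2}{p^j},\qquad g_k:=\frac{G(1+k)^2}{G(1+2k)}.\]
Here $d_k(n)$ are the Dirichlet coefficients of $\zeta^k(s)$, and $G$ is the Barnes function. The formula is classical for $k=1,2$ and open for all other $k>0$. Lower bounds of the right order are known for all $k>0$ \cite{RS,HS}. Upper bounds of the right order are known for $k\le2$ \cite{HRS}, and for all $k>0$ on the Riemann hypothesis \cite{Harper}. Beyond the fourth moment, the unconditional upper bounds lose a power of $T$; see \cite{dFP} for recent progress. The factor $g_k$ was found by computing with random unitary matrices. For integers $k$, it also emerges from conjectural asymptotic formulas for the off-diagonal terms in mean squares of long Dirichlet polynomials \cite{CGo,CFKRS,CK}.

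Discarding the off-diagonal terms leads to pseudomoments. The pseudomoment of a Dirichlet polynomial $f(s)=\sum b_nn^{-s}$ is
\[\|f\|_2^2:=\lim_{T\to\infty}\frac1T\int_0^T|f(it)|^2\,dt=\sum_n|b_n|^2,\]
the square of its norm in the Hardy space $\mathcal H^2$. Conrey and Gamburd \cite{CG} proved that $Z_N(s):=\sum_{n\le N}n^{-1/2-s}$ satisfies $\|Z_N^k\|_2^2\sim a_k\gamma_k(\log N)^{k^2}$ for positive integers $k$, with $\gamma_k$ the volume of a polytope. Bondarenko, Brevig, Saksman, Seip, and Zhao \cite{BBSSZ} studied real $k$ and asked how averages over $[T,2T]$ compare with averages over the whole line. Gerspach \cite{Gerspach} later found the order of magnitude for small $k$, and Brevig and Heap \cite{BH} sharpened the estimates for large $k$. In these results the order and the arithmetic factor agree with \eqref{eq:KS}, but the remaining constant does not. For instance, $\gamma_2=1/6$ while $g_2=1/12$.

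Our starting point is that $Z_N^k$ is only one of many Dirichlet polynomials that represent $\zeta^k$ on $[T,2T]$. The moment is the same for all of them, and the pseudomoment is not. We will show that the constant $g_k$ appears when we choose the best one.

Set $L:=\log T$. Given real numbers $\alpha_1,\dots,\alpha_m$ with sum $k$ and a weight $w$ in $C_c^\infty(\mathbb R^m)$, consider
\begin{equation}\label{eq:trunc}
F_T(s)=\sum_{n_1,\dots,n_m\ge1}\frac{d_{\alpha_1}(n_1)\cdots d_{\alpha_m}(n_m)}{(n_1\cdots n_m)^{1/2+s}}\,w\Big(\frac{\log n_1}{L},\dots,\frac{\log n_m}{L}\Big).
\end{equation}
A finite sum $F=(F_T)$ of such families is a \emph{truncation of order $k$}. The exponents and weights may vary from term to term, but they do not depend on $T$. We will see that
\[\gamma(F):=\lim_{T\to\infty}\frac{\|F_T\|_2^2}{a_kL^{k^2}}\]
always exists. A truncation is \emph{null} if it is a sum of terms \eqref{eq:trunc} in which $\alpha_1=1$ and $w(u)$ is supported in $u_1>1$. Null truncations are thus built from multiples of smooth zeta sums of length greater than $T$. They are $O(T^{-\infty})$, that is, smaller than every negative power of $T$, when $s=it$ and $T\le t\le 2T$.

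By a \emph{cutoff} we mean a function $\chi$ in $C_c^\infty(\mathbb R)$ such that $0\le\chi\le1$ and $\chi=1$ near $[0,1]$. For a cutoff $\chi$, the sum $B_0(s):=\sum_n\chi(\log n/L)n^{-1/2-s}$ satisfies $B_0(it)=\zeta(1/2+it)+O(T^{-\infty})$ on $[T,2T]$. We write $\Delta(u):=\prod_{i<j}(u_j-u_i)$.

\begin{theorem}\label{thm:min}
For every real $k>0$,
\begin{equation}\label{eq:min}
\lim_{z\to0^+}\ \inf_R\ \lim_{T\to\infty}\frac{\big\|\zeta^k(1/2+z/L+s)-R_T(s)\big\|_2^2}{(\log T)^{k^2}}=a_kg_k,
\end{equation}
where $R$ runs through the null truncations of order $k$. If $k$ is an integer, then also
\[\inf_R\gamma(B_0^k-R)=g_k.\]
This infimum is approached by taking $m=k$, $\alpha_1=\dots=\alpha_k=1$, and
\begin{equation}\label{eq:opt}
w(u)=\frac{1}{1!\,2!\cdots k!}\,\Delta\Big(\frac{\partial}{\partial u}\Big)\big[\Delta(u)\chi(u_1)\cdots\chi(u_k)\big]
\end{equation}
in \eqref{eq:trunc}, and letting the support of the cutoff $\chi$ shrink to $[0,1]$.
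\end{theorem}

The extremal problem in \eqref{eq:min} involves no random matrices, no zeros, and no off-diagonal terms. The height $T$ enters only through the cancellation in long zeta sums. For integers $k$, the theorem shows that \eqref{eq:KS} says exactly that the off-diagonal terms of the optimal truncations \eqref{eq:opt} contribute nothing in the limit.

It follows that if moments never exceed pseudomoments, then the upper bound in \eqref{eq:KS} holds for integers $k$. It is much less clear that such an inequality should give the matching lower bound. Our second theorem shows that it does, for real $k$ as well, and that one may even lose a constant factor.

\begin{theorem}\label{thm:crit}
Let $k>0$, and suppose that $k$ is rational or that the Riemann hypothesis is true. Then the asymptotic formula \eqref{eq:KS} follows from either of these two upper bounds.
\begin{enumerate}
\item[(U1)] For every truncation $F$ of order $k$,
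\[\limsup_{T\to\infty}\frac{1}{TL^{k^2}}\int_T^{2T}|F_T(it)|^2\,dt\le a_k\gamma(F).\]
\item[(U2)] For every truncation $F$ of order $k$, there is a constant $C$ with the following property. If $r\ge1$ and $T\ge T_0(F,r)$, then every product $P(s)=\prod_{j=1}^rF_T(s+ih_j)$ with $0\le h_j\le e^{\sqrt L}$ satisfies
\[\frac1T\int_T^{2T}|P(it)|^2\,dt\le C\|P\|_2^2.\]
\end{enumerate}
\end{theorem}

We do not prove (U1) or (U2), and so \eqref{eq:KS} remains open. What the theorem does is to reduce an asymptotic formula to an inequality in which $g_k$ does not appear. The derivations of $g_k$ in \cite{CGo,CFKRS,CK} require exact main terms for the off-diagonal sums, and they concern integers $k$. Theorem~\ref{thm:crit} asks only for a bound from above by the diagonal. Nor does (U1) go beyond the usual model: Lemmas~\ref{lem:cue} and \ref{lem:zeta} show that it is \emph{equivalent} to the random matrix prediction for the mean squares of all truncations of order $k$. The essential feature of (U2) is that $C$ does not grow with $r$. The proof would tolerate $C=e^{o(r)}$, whereas the constants produced by the method of \cite{Harper} grow very rapidly with the number of factors.

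Theorem~\ref{thm:min} has a classical counterpart in finite dimensions. The symmetric functions modulo the elementary symmetric functions of degree greater than $N$ embed isometrically in $L^2(U(N))$. This fact underlies the computations of Diaconis and Shahshahani \cite{DS} and of Bump and Gamburd \cite{BG}, and we use it to evaluate our constant. A different way of imposing the constraints of an $L$-function on a random Euler product has been proposed by Sawin \cite{Sawin} over function fields. The main new ingredient here is a uniqueness statement, Theorem~\ref{thm:rigid}. It says that only one quadratic form is bounded by the pseudomoment and compatible with three standard facts: the cancellation in long zeta sums, the mean value theorem for short Dirichlet polynomials, and the functional equation.

We establish this rigidity theorem in the next section. Its proof uses the vertex operators of the boson--fermion correspondence (see \cite{Frenkel}), for which we derive what we need directly. Theorem~\ref{thm:min} is deduced in Section~\ref{se:min}. In Section~\ref{se:crit}, we prove Theorem~\ref{thm:crit} with the help of the tensor power trick and Heath-Brown's convexity method for fractional moments \cite{HB}.

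\section{A rigidity theorem}\label{se:rigid}
In this section, $k$ is any real number. Let $\mathbb C_+$ be the open right half-plane. A \emph{divisor} of degree $k$ is a finite sum $D=\sum_i\alpha_i\delta_{z_i}$ with $z_i$ in $\mathbb C_+$, $\alpha_i$ real, and $\sum_i\alpha_i=k$. We attach to it the Dirichlet series
\[E_D(s):=\prod_i\zeta^{\alpha_i}(1/2+s+z_i/L),\]
which belongs to $\mathcal H^2$.

We will need weights that are not compactly supported. Let $\mathcal S$ be the class of smooth functions $w$ on some $\mathbb R^m$ for which there is a $\delta>0$ such that every derivative of $w$ is $O(e^{-\delta\sum|u_i|})$. A finite sum of series \eqref{eq:trunc} with weights in $\mathcal S$ is a \emph{smooth series of order $k$}. Only the values of $w$ on $[0,\infty)^m$ matter, so $E_D$ is a smooth series. The product of two smooth series is a smooth series, and the orders add. With $\tilde w(z):=\int w(u)e^{u\cdot z}\,du$, Laplace inversion shows that \eqref{eq:trunc} equals
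\begin{equation}\label{eq:mellin}
\frac1{(2\pi i)^m}\int_{\mre z_i=c}\tilde w(z)E_{\sum\alpha_i\delta_{z_i}}\,dz,\qquad 0<c<\delta.
\end{equation}
The function $\tilde w$ decays rapidly on these lines.

\begin{lemma}\label{lem:gram}
There is a Hilbert space $\mathcal F_k$, the closed span of vectors $e_D$ indexed by the divisors of degree $k$, such that
\begin{equation}\label{eq:gram}
\langle e_D,e_{D'}\rangle=\prod_{i,j}\big(z_i+\overline{z_j'}\big)^{-\alpha_i\alpha_j'},
\end{equation}
with principal branches. For a smooth series $F$ of order $k$, let $[F]$ be the vector obtained by replacing each $E_D$ by $e_D$ in \eqref{eq:mellin}. Then
\begin{equation}\label{eq:norm}
\lim_{T\to\infty}\frac{\|F_T\|_2^2}{a_kL^{k^2}}=\|[F]\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Comparing Euler products, we find that
\[\langle E_D,E_{D'}\rangle=\mathcal A\prod_{i,j}\zeta^{\alpha_i\alpha_j'}\Big(1+\frac{z_i+\overline{z_j'}}{L}\Big).\]
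Here $\mathcal A$ is an Euler product whose factors are $1+O(p^{-2})$, uniformly in the points and in $T$. It is therefore bounded, and it tends to $a_k>0$ when the points are fixed and $T\to\infty$. Hence $\langle E_D,E_{D'}\rangle/(a_kL^{k^2})$ tends to the right-hand side of \eqref{eq:gram}. That kernel is consequently positive semidefinite, and $\mathcal F_k$ exists.

If $\mre z\ge c>0$, then
\[L(1+|z|)^{-2}\ll_c|\zeta(1+z/L)|\ll_cL.\]
For the lower bound, we use the pole when $|z|\le L/2$ and the inequality $|\zeta(1+z/L)|\ge1/\zeta(1+c/L)$ otherwise. Thus $L^{-k^2}\langle E_D,E_{D'}\rangle$ grows at most polynomially in the points, uniformly in $T$. Now \eqref{eq:norm} follows from \eqref{eq:mellin} by dominated convergence.
\end{proof}

By \eqref{eq:norm}, the vector $[F]$ depends only on the family $(F_T)$. In particular, $[E_D]=e_D$. The vector $e_D$ is holomorphic in the points $z_i$ and grows at most polynomially when $\mre z_i\ge c$. It follows that a single term \eqref{eq:trunc} satisfies
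\begin{equation}\label{eq:cont}
\|[F]\|\ll_{\alpha,c}\sum_{|\beta|\le M}\int|\partial^\beta w(u)|e^{c(u_1+\dots+u_m)}\,du
\end{equation}
for some $M=M(\alpha)$. Cutting off the weights, we see that the vectors of truncations are dense in $\mathcal F_k$.

Let $\mathcal N_k$ be the closure of the set of vectors of null truncations of order $k$, and set
\[\rho(v):=\dist(v,\mathcal N_k),\qquad\rho(F):=\rho([F]).\]
We write $v\equiv v'$ if $v-v'$ is in $\mathcal N_k$. For $g$ in $\mathcal S$, put $B_g(s):=\sum_ng(\log n/L)n^{-1/2-s}$. We fix a cutoff $\chi$ and, for complex $x$, abbreviate $B_g$ to $B_x$ when $g(u)=e^{-xu}\chi(u)$.

We record two consequences of \eqref{eq:cont}. First, the product of a null truncation and a smooth series has $\rho=0$. Second, if $F$ is a smooth series of order $k-1$, then
\begin{equation}\label{eq:null}
[B_gF]\equiv0\qquad\text{whenever $g$ vanishes on $[0,1]$.}
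\end{equation}
Indeed, we may assume that $g=0$ on $(-\infty,1]$, translate $g$ slightly to the right, and cut off all weights. In particular, $[B_xF]\equiv[E_{\delta_x}F]$ for $x$ in $\mathbb C_+$.

For a divisor $D=\sum\alpha_i\delta_{z_i}$, set
\[\phi_D(x):=\prod_i(z_i-x)^{\alpha_i},\qquad\mre x<\min_i\mre z_i.\]
The next lemma is a form of the canonical anticommutation relation.

\begin{lemma}\label{lem:car}
Let $h$ be a function of one variable in $\mathcal S$. The formula
\[\psi_he_D:=\frac1{2\pi i}\int_{\mre x=\varepsilon}\tilde h(x)\phi_D(x)e_{D+\delta_x}\,dx,\]
where $\varepsilon>0$ is small, defines an operator $\psi_h\colon\mathcal F_{k-1}\to\mathcal F_k$ of norm at most $\|h\|_{L^2(\mathbb R)}$.
\end{lemma}

\begin{proof}
Put $h^*(x):=\overline{\tilde h(-\overline x)}$, and define vectors in $\mathcal F_{k-2}$ by
\[\psi_h'e_D:=\frac1{2\pi i}\int_{\mre x=\varepsilon}h^*(x)\phi_D(x)^{-1}e_{D-\delta_x}\,dx.\]
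Fix $D$ and $D'$ of degree $k-1$, and let
\[\Phi(x):=\prod_i(z_i-x)^{\alpha_i}\prod_j\big(\overline{z_j'}+x\big)^{-\alpha_j'}.\]
Both $\Phi$ and $1/\Phi$ are holomorphic and of polynomial growth in the strip $|\mre x|\le\varepsilon$. By \eqref{eq:gram},
\[\big\langle\phi_D(x)^{\pm1}e_{D\pm\delta_x},\,\phi_{D'}(x')^{\pm1}e_{D'\pm\delta_{x'}}\big\rangle=\frac{\langle e_D,e_{D'}\rangle}{x+\overline{x'}}\bigg(\frac{\Phi(x)}{\Phi(-\overline{x'})}\bigg)^{\pm1}.\]
Consider the integral
\[I(\sigma):=\frac1{(2\pi i)^2}\int_{\mre\xi=-\sigma}\int_{\mre x=\sigma}\frac{\tilde h(x)h^*(\xi)\Phi(x)}{(x-\xi)\Phi(\xi)}\,dx\,d\xi.\]
Substituting $\xi=-\overline{x'}$, we get $\langle\psi_he_D,\psi_he_{D'}\rangle=I(\varepsilon)\langle e_D,e_{D'}\rangle$. Renaming $(x,-\overline{x'})$ as $(\xi,x)$, we get $\langle\psi'_he_D,\psi'_he_{D'}\rangle=-I(-\varepsilon)\langle e_D,e_{D'}\rangle$.

We move the $\xi$-line to the imaginary axis in both integrals. The difference of the two inner integrals is then the residue at $x=\xi$, so
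\[I(\varepsilon)-I(-\varepsilon)=\frac1{2\pi}\int_{\mathbb R}|\tilde h(i\tau)|^2\,d\tau=\|h\|_{L^2}^2.\]
Hence $\|\psi_hv\|^2+\|\psi_h'v\|^2=\|h\|_{L^2}^2\|v\|^2$ for every finite linear combination $v$ of the vectors $e_D$.
\end{proof}

On $[T,2T]$, the quotient $\zeta(1/2+it-\overline y/L)/\zeta(1/2+it+y/L)$ has modulus close to $e^{\mre y}$, by the functional equation. The key step is to show that multiplication by this quotient increases $\rho$ by no more than the same factor.

\begin{lemma}\label{lem:contr}
If $y$ is in $\mathbb C_+$ and $F$ is a smooth series of order $k$, then
\[\rho\big(B_{-\overline y}E_{-\delta_y}F\big)\le e^{\mre y}\rho(F).\]
\end{lemma}

\begin{proof}
By \eqref{eq:gram}, the rule
\[\Gamma e_D:=\frac{\sqrt{2\mre y}}{\phi_D(-\overline y)}\,e_{D-\delta_y}\]
preserves inner products. It therefore defines an isometry $\Gamma\colon\mathcal F_k\to\mathcal F_{k-1}$.

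Fix $\eta>0$ and a smooth function $0\le\theta\le1$ that equals $1$ on $(-\infty,1]$ and $0$ on $[1+\eta,\infty)$. Let $h(u):=e^{\overline yu}\theta(u)$. By Lemma~\ref{lem:car}, the operator $\mathcal U:=\sqrt{2\mre y}\,\psi_h\Gamma$ has norm at most $e^{(1+\eta)\mre y}$. We claim that
\begin{equation}\label{eq:cong}
\mathcal U[F]\equiv\big[B_{-\overline y}E_{-\delta_y}F\big].
\end{equation}
In view of \eqref{eq:mellin}, it is enough to check this for $F=E_D$.

Put $D':=D-\delta_y$. Then $\psi_he_{D'}=[B_gE_{D'}]$, where
\[g(u):=\frac1{2\pi i}\int_{\mre x=\varepsilon}\tilde h(x)\phi_{D'}(x)e^{-ux}\,dx.\]
This function is in $\mathcal S$, because $\tilde h\phi_{D'}$ is holomorphic and rapidly decreasing in the strip $|\mre x|\le\varepsilon$. Integration by parts gives
\[\tilde h(x)=-\frac1{x+\overline y}\int_1^{1+\eta}\theta'(u)e^{(x+\overline y)u}\,du.\]
Thus $\tilde h$ is meromorphic, with a single pole at $-\overline y$ of residue $1$. Moreover, $\tilde h(x)\ll_Me^{\mre x}|x|^{-M}$ for every $M$ when $\mre x\le\varepsilon$ and $|x|$ is large. For $u\le1$, we may therefore move the line of integration to $-\infty$ and obtain
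\[g(u)=\phi_{D'}(-\overline y)e^{\overline yu}=\frac{\phi_D(-\overline y)}{2\mre y}\,e^{\overline yu}.\]
Now \eqref{eq:cong} follows from \eqref{eq:null}.

Finally, let $R$ be a null truncation of order $k$. Applying \eqref{eq:cong} to $F-R$, we get
\[\rho\big(B_{-\overline y}E_{-\delta_y}F\big)=\rho\big(B_{-\overline y}E_{-\delta_y}(F-R)\big)\le e^{(1+\eta)\mre y}\|[F-R]\|.\]
We take the infimum over $R$ and let $\eta\to0$.
\end{proof}

Call a truncation of order $k$ \emph{short} if it is a single term \eqref{eq:trunc} with $m=1$ and $w$ supported in $(-\infty,1)$. For a Hermitian form $q$ on $\mathcal F_k$, we write $q(v):=q(v,v)$ and $q(F):=q([F])$.

\begin{theorem}\label{thm:rigid}
Let $q$ be a Hermitian form on $\mathcal F_k$ such that $0\le q(v)\le\|v\|^2$ for all $v$. Suppose that
\begin{enumerate}
\item[(a)] $q(R)=0$ for every null truncation $R$;
\item[(b)] $q(A)=\|[A]\|^2$ for every short truncation $A$;
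\item[(c)] $q(B_{-\overline y}F)=e^{2\mre y}q(B_yF)$ for every $y$ in $\mathbb C_+$ and every truncation $F$ of order $k-1$.
\end{enumerate}
Then $q(v)=\rho(v)^2$ for every $v$ in $\mathcal F_k$.
\end{theorem}

\begin{proof}
By (a), the form $q$ vanishes on $\mathcal N_k$, whence $q\le\rho^2$. The set
\[\mathcal E:=\{v:q(v)=\rho(v)^2\}\]
is the kernel of a bounded nonnegative form, and so it is a closed subspace. It contains $\mathcal N_k$, and by (b) it contains $[A]$ for every short $A$. We will enlarge it in three steps.

Suppose first that $F$ is a smooth series with $[F]$ in $\mathcal E$. By \eqref{eq:cont}, condition (c) extends to smooth series. We apply it to $E_{-\delta_y}F$ and note that $[B_yE_{-\delta_y}F]\equiv[F]$. Together with Lemma~\ref{lem:contr}, this gives
\[e^{2\mre y}q(F)=q\big(B_{-\overline y}E_{-\delta_y}F\big)\le\rho\big(B_{-\overline y}E_{-\delta_y}F\big)^2\le e^{2\mre y}\rho(F)^2=e^{2\mre y}q(F).\]
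Hence $[B_xE_{-\delta_y}F]$ is in $\mathcal E$ when $x=-\overline y$. This vector is a holomorphic function of $(x,y)$ in $\mathbb C\times\mathbb C_+$, and a holomorphic function that vanishes for $x=-\overline y$ vanishes identically. Taking inner products with $\mathcal E^\perp$, we conclude that the vector lies in $\mathcal E$ for all $(x,y)$. In particular, $[E_{\delta_x-\delta_y}F]$ is in $\mathcal E$ for $x,y$ in $\mathbb C_+$. By induction,
\begin{equation}\label{eq:AE}
[AE_D]\in\mathcal E
\end{equation}
whenever $A$ is short and $D$ has degree $0$ and integer coefficients.

Next we extend \eqref{eq:AE} to real coefficients. Any $D$ of degree $0$ is a sum of divisors $\alpha(\delta_z-\delta_1)$. We replace each of them by
\[\sum_{j=0}^{n-1}\big(\delta_{1+(j+\alpha)\tau}-\delta_{1+j\tau}\big),\qquad\tau:=\frac{z-1}{n},\]
and call the result $D_n$. For large $n$, this is a divisor with integer coefficients. If $f$ is holomorphic in $\mathbb C_+$, then $\int f\,dD_n$ is a sum of Riemann sums for $f'$ up to an error $O(1/n)$, and it tends to $\int f\,dD$. It is also bounded in terms of the supremum of $|f'|$ on a fixed compact set. Applying this to the logarithm of \eqref{eq:gram} in each variable, we see that $e_{k\delta_x+D_n}\to e_{k\delta_x+D}$ in norm for each $x$ in $\mathbb C_+$, and that $\|e_{k\delta_x+D_n}\|\ll\|e_{k\delta_x}\|$ uniformly in $x$ and $n$. By \eqref{eq:mellin} and dominated convergence, $[AE_{D_n}]\to[AE_D]$.

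Finally, let $D$ be any divisor of degree $k$, and let $\lambda$ be large. Choose $\theta$ in $C_c^\infty((-1,1))$ equal to $1$ on $[0,1/2]$. Let $A_\lambda$ be the short truncation with weight $e^{-\lambda u}\theta(u)$. Then $E_{k\delta_\lambda}-A_\lambda$ has the weight
\[g_\lambda(u):=e^{-\lambda u}(1-\theta(u))\mathbf 1_{u>0},\]
which is supported in $u\ge1/2$. Therefore
\[e_D-[A_\lambda E_{D-k\delta_\lambda}]=\frac1{2\pi i}\int_{\mre x=1}\tilde g_\lambda(x)\,e_{D+k\delta_x-k\delta_\lambda}\,dx.\]
Here $\tilde g_\lambda(x)\ll_M\lambda^Me^{-\lambda/2}|x|^{-M}$ for every $M$, while the vector in the integrand grows at most polynomially in $\lambda$ and $|x|$. The right-hand side thus tends to $0$ as $\lambda\to\infty$. By \eqref{eq:AE}, every $e_D$ is in $\mathcal E$, and so $\mathcal E=\mathcal F_k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:min}}\label{se:min}
By Theorem~\ref{thm:rigid}, we may compute $\rho$ from any form that satisfies its hypotheses. Random unitary matrices provide one.

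Let $U$ be distributed according to Haar measure on $U(N)$, and expand
\[\det(I-\omega U)^\alpha=\sum_{j\ge0}c_\alpha(j)\omega^j,\qquad|\omega|<1.\]
To the term \eqref{eq:trunc}, with $w$ in $\mathcal S$, we associate
\[F^N(U):=\sum_{j_1,\dots,j_m\ge0}c_{\alpha_1}(j_1)\cdots c_{\alpha_m}(j_m)\,w(j_1/N,\dots,j_m/N),\]
and we extend this definition additively.

\begin{lemma}\label{lem:cue}
For every smooth series $F$ of order $k$,
\[\rho(F)^2=\lim_{N\to\infty}N^{-k^2}\,\mathbb E\,|F^N(U)|^2.\]
\end{lemma}

\begin{proof}
We use the following standard facts (see \cite[Ch.~I]{Macdonald} and \cite{DS}). The Schur functions $s_\mu$ form an orthonormal basis for the symmetric functions with the Hall inner product. When evaluated at the eigenvalues of $U$, those with at most $N$ rows are orthonormal in $L^2(U(N))$, and the others vanish. Hence
\begin{equation}\label{eq:hall}
\mathbb E\,|f(U)|^2\le\|f\|_{\mathrm{Hall}}^2,
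\end{equation}
with equality if $f$ has degree at most $N$. Moreover, if $p_j$ denotes the $j$th power sum, then
\[\Big\langle\exp\sum_j\frac{b_jp_j}{j},\ \exp\sum_j\frac{b_j'p_j}{j}\Big\rangle_{\mathrm{Hall}}=\exp\sum_j\frac{b_j\overline{b_j'}}{j}.\]

The coefficient $c_\alpha(j)$ is a symmetric function of degree $j$. We have $E_D^N=\prod_i\det(I-e^{-z_i/N}U)^{\alpha_i}$, and so
\[\langle E_D^N,E_{D'}^N\rangle_{\mathrm{Hall}}=\prod_{i,j}\Big(1-e^{-(z_i+\overline{z_j'})/N}\Big)^{-\alpha_i\alpha_j'}.\]
Since $1/N\ll_c|1-e^{-z/N}|\le|z|/N$ for $\mre z\ge c$, the proof of Lemma~\ref{lem:gram} shows that $N^{-k^2}\|F^N\|_{\mathrm{Hall}}^2\to\|[F]\|^2$. By \eqref{eq:hall}, the limit of $N^{-k^2}\mathbb E|F^N|^2$ along any free ultrafilter is at most $\|[F]\|^2$. It therefore depends only on $[F]$ and defines a form $q$ on $\mathcal F_k$ with $0\le q\le\|\cdot\|^2$.

Condition (a) of Theorem~\ref{thm:rigid} holds because $c_1(j)=0$ for $j>N$. Condition (b) is the case of equality in \eqref{eq:hall}. For (c), we note that $B_x^N=\det(I-e^{-x/N}U)$ and that
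\[|\det(I-e^{\overline y/N}U)|=e^{\mre y}|\det(I-e^{-y/N}U)|.\]
Hence $q=\rho^2$ for every ultrafilter, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Keating and Snaith \cite{KS} proved that, for $k>0$,
\begin{equation}\label{eq:cueKS}
\mathbb E\,|\det(I-U)|^{2k}\sim g_kN^{k^2}.
\end{equation}
For $0<r<1$, we have
\[r^{kN}\,\mathbb E\,|\det(I-U)|^{2k}\le\mathbb E\,|\det(I-rU)|^{2k}\le\mathbb E\,|\det(I-U)|^{2k}.\]
The first inequality holds because $|1-r\omega|^2\ge r|1-\omega|^2$ when $|\omega|=1$. The second follows from subharmonicity and the rotation invariance of Haar measure. With $r=e^{-z/N}$, Lemma~\ref{lem:cue} gives
\begin{equation}\label{eq:rhoz}
e^{-kz}g_k\le\rho(E_{k\delta_z})^2\le g_k,\qquad z>0.
\end{equation}
By \eqref{eq:norm}, the infimum in \eqref{eq:min} equals $a_k\rho(E_{k\delta_z})^2$. This proves \eqref{eq:min}.

Now let $k$ be an integer. Since $(B_0^k)^N=\det(I-U)^k$, Lemma~\ref{lem:cue} and \eqref{eq:cueKS} show that $\rho(B_0^k)^2=g_k$, which is the second assertion.

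Let $F$ be the truncation with weight \eqref{eq:opt}. The identity $\Delta(\partial/\partial u)\Delta(u)=1!\,2!\cdots k!$ shows that $w=1$ near $[0,1]^k$. The weight of $F-B_0^k$ thus vanishes near this cube. On $[0,\infty)^k$, a partition of unity splits it into pieces supported in the sets $u_j>1$, and so $F-B_0^k$ is null.

Write $w=\Delta(\partial/\partial u)w_0$, where $w_0(u)=\Delta(u)\chi(u_1)\cdots\chi(u_k)/(1!\cdots k!)$. Then $\tilde w(z)=\Delta(-z)\tilde w_0(z)$. Cauchy's determinant formula gives
\[\Delta(z)\overline{\Delta(z')}\prod_{i,j}\frac1{z_i+\overline{z_j'}}=\det\bigg(\int_0^\infty e^{-(z_i+\overline{z_j'})u}\,du\bigg)_{i,j}.\]
Since $w_0$ is antisymmetric, it follows from \eqref{eq:mellin} and \eqref{eq:gram} that
\[\gamma(F)=k!\int_{[0,\infty)^k}w_0(u)^2\,du\ \longrightarrow\ \frac{k!}{(1!\cdots k!)^2}\int_{[0,1]^k}\Delta(u)^2\,du=\prod_{j=0}^{k-1}\frac{j!}{(k+j)!}=g_k\]
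as the support of $\chi$ shrinks to $[0,1]$. The last integral is a case of Selberg's integral.
\end{proof}

\section{Proof of Theorem~\ref{thm:crit}}\label{se:crit}
We need four lemmas. The first is a standard smooth approximation to $\zeta(s)$, and it also justifies the claims about null truncations and $B_0$ made in the introduction.

\begin{lemma}\label{lem:sums}
Uniformly for $T\le t\le2T$, we have $B_x(it)=\zeta(1/2+it+x/L)+O(T^{-\infty})$ for each fixed complex $x$, and $R_T(it)=O(T^{-\infty})$ for each null truncation $R$.
\end{lemma}

\begin{proof}
Let $g$ be a smooth function that equals $\kappa e^{-xu}$ for $u\le1+\eta$, where $\eta>0$, and vanishes for large $u$. As in the proof of Lemma~\ref{lem:contr}, $\tilde g$ is meromorphic, with at most a simple pole at $x$, of residue $\kappa$. For large $T$,
\[\sum_ng\Big(\frac{\log n}{L}\Big)n^{-1/2-it}=\frac1{2\pi i}\int_{\mre z=L}\tilde g(z)\zeta(1/2+it+z/L)\,dz.\]
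We move the line of integration to $\mre z=-\lambda L$, with $\lambda$ large and fixed. There $\tilde g(z)\ll_MT^{-(1+\eta)\lambda}|z|^{-M}$ and $\zeta(1/2+it+z/L)\ll(T+|z|)^\lambda$, so the new integral is $O(T^{-\eta\lambda})$. The pole of $\zeta$ contributes $O(T^{-\infty})$ by the rapid decay of $\tilde g$. The pole at $x$ contributes $\kappa\zeta(1/2+it+x/L)$.

The first assertion is the case $\kappa=1$. For the second, we apply the case $\kappa=0$ to the sum over $n_1$ in \eqref{eq:trunc}. The estimate is uniform in $n_2,\dots,n_m$, and we sum trivially over these $T^{O(1)}$ values.
\end{proof}

\begin{lemma}\label{lem:zeta}
Let $W=W_T$ be functions with $0\le W\le1$ that are supported in $[T,2T]$ and equal $1$ on an interval of length $(1+o(1))T$. For a truncation $F$ of order $k$, set
\[q_T(F):=\frac1{a_kTL^{k^2}}\int|F_T(it)|^2W(t)\,dt.\]
If $\limsup q_T(F)\le\gamma(F)$ for every $F$, then $q_T(F)\to\rho(F)^2$ for every $F$.
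\end{lemma}

\begin{proof}
Take any sequence of values of $T$ tending to infinity, and let $q(F)$ be the limit of $q_T(F)$ along a free ultrafilter. By assumption, $q(F)\le\|[F]\|^2$, so $q$ extends to a form on $\mathcal F_k$ with $0\le q\le\|\cdot\|^2$.

Condition (a) of Theorem~\ref{thm:rigid} follows from Lemma~\ref{lem:sums}. Condition (b) follows from the Montgomery--Vaughan mean value theorem
\[\int_I\Big|\sum_{n\le N}b_nn^{-it}\Big|^2dt=(|I|+O(N))\sum_{n\le N}|b_n|^2\]
(see \cite{MV}), since a short truncation has length $o(T)$. Finally, the functional equation and Stirling's formula give
\begin{equation}\label{eq:fe}
|\zeta(1/2+it-\overline y/L)|=\big(e^{\mre y}+o(1)\big)|\zeta(1/2+it+y/L)|
\end{equation}
uniformly for $T\le t\le2T$. Condition (c) follows from \eqref{eq:fe} and Lemma~\ref{lem:sums}, because truncations are $O(T^{O(1)})$. Hence $q=\rho^2$ for every sequence and every ultrafilter.
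\end{proof}

From now on, set $H:=e^{\sqrt L}$ and $I_j:=[T+jH,2T-jH]$. The next lemma removes the constant from (U2).

\begin{lemma}\label{lem:tensor}
If \textup{(U2)} holds, then every truncation $F$ of order $k$ satisfies
\begin{equation}\label{eq:one}
\limsup_{T\to\infty}\frac1{TL^{k^2}}\int_{I_1}|F_T(it)|^2\,dt\le a_k\gamma(F).
\end{equation}
\end{lemma}

\begin{proof}
Write $F_T(s)=\sum b_nn^{-s}$. The sum has length $T^{O(1)}$, and $b_n\ll d_\kappa(n)n^{-1/2}$ for some positive integer $\kappa$. Let $f$ be a Steinhaus random multiplicative function, and put
\[X:=\frac1H\int_0^H\Big|\sum_nb_nf(n)n^{-ih}\Big|^2dh.\]
Then $\mathbb EX=\|F_T\|_2^2$, and $\mathbb EX^r$ is the average of $\|P\|_2^2$ over $(h_1,\dots,h_r)$ in $[0,H]^r$. We average the inequality in (U2) over these shifts and apply Jensen's inequality in $t$. This yields
\[\bigg(\frac1T\int_{I_1}|F_T(it)|^2dt\bigg)^r\le\frac1T\int_T^{2T}\bigg(\frac1H\int_0^H|F_T(it+ih)|^2dh\bigg)^rdt\le C\,\mathbb EX^r.\]
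It suffices to show that $\mathbb EX^r=(\mathbb EX)^r+o(1)$ for each fixed $r$, since we may then take $r$th roots and let first $T$ and then $r$ tend to infinity.

For coprime $m$ and $n$, the coefficient of $f(m)\overline{f(n)}$ in $X$ is
\[\ll L^{O(1)}\,\frac{d_\kappa(m)d_\kappa(n)}{\sqrt{mn}}\,\min\Big(1,\frac1{H|\log(m/n)|}\Big),\]
and it vanishes unless $m,n\le T^{O(1)}$. The variance of $X$ is the sum of the squared moduli of these coefficients over $m\ne n$. The pairs with $|\log(m/n)|>H^{-1/2}$ contribute $O(L^{O(1)}/H)$. For the remaining pairs, we use
\[\frac{2d_\kappa(m)^2d_\kappa(n)^2}{mn}\le\frac{d_\kappa(m)^4}{m^2}+\frac{d_\kappa(n)^4}{n^2}\]
and note that each $m$ is paired with $O(mH^{-1/2})$ integers $n\neq m$. Hence the variance is $O(L^{O(1)}H^{-1/2})$.

For each fixed positive integer $j$, we also have $\mathbb EX^j\le\|F_T^j\|_2^2\ll L^{O(1)}$. The Cauchy--Schwarz inequality now gives $\mathbb EX^r-(\mathbb EX)^r\ll L^{O(1)}H^{-1/4}=o(1)$.
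\end{proof}

We now fix the weight
\[W(t):=\exp\big(-\dist(t,I_3)/L^2\big)\,\mathbf 1_{I_1}(t).\]
For a function $f$ and an exponent $p>0$, we set
\[J(f,p;\sigma):=\frac1T\int|f(\sigma+it)|^pW(t)\,dt+e^{-L^2}.\]
Our last lemma is a local form of the classical convexity theorem for such means.

\begin{lemma}\label{lem:convex}
Let $1/4\le\sigma_0<\sigma_1\le2$. Suppose that $f$ is continuous and $O(T^{O(1)})$ on the rectangle $\sigma_0\le\mre s\le\sigma_1$, $T\le\mim s\le2T$, and holomorphic in its interior. Then, uniformly for $0\le\theta\le1$,
\[J\big(f,p;(1-\theta)\sigma_0+\theta\sigma_1\big)\le(1+o(1))\,J(f,p;\sigma_0)^{1-\theta}J(f,p;\sigma_1)^\theta.\]
\end{lemma}

\begin{proof}
On the rectangle $\sigma_0\le\mre s\le\sigma_1$, $|\mim s|\le L$, consider
\[\varphi(s):=\log\bigg(\frac1T\int_{I_2}|f(s+it)|^pW(t)\,dt+e^{-L^2}\bigg).\]
Sums and integrals of functions with subharmonic logarithm again have this property, so $\varphi$ is subharmonic. It is also $O(L^2)$.

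A shift of $t$ by at most $L$ changes $W$ by a factor $1+O(1/L)$ on $I_2$, and $W\ll e^{-L^3}$ at distance at least $H/2$ from $I_3$. Hence $\varphi(s)=\log J(f,p;\mre s)+O(1/L)$. Subtract from $\varphi$ the affine function of $\mre s$ that agrees with $\log J$ at $\sigma_0$ and $\sigma_1$. The difference is $O(1/L)$ on the vertical sides and $O(L^2)$ on the horizontal sides. Seen from the real axis, the horizontal sides have harmonic measure $O(e^{-L})$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Both (U1) and (U2) imply \eqref{eq:one}, so Lemma~\ref{lem:zeta} applies to the weight $W$. To pass from truncations to $|\zeta|^{2k}$, we follow the method of Heath-Brown \cite{HB}.

If $k$ is rational, write $k=\ell/b$ with positive integers $\ell$ and $b$. Otherwise, put $\ell=k$ and $b=1$. In either case, $\zeta^\ell(s)$ is holomorphic for $\mre s>1/2$ and $\mim s>1$, and it is continuous up to the critical line. This is the only place where we use the Riemann hypothesis. For a large parameter $\lambda$, let
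\[S(s):=\sum_n\chi\Big(\frac{\log n}{\lambda L}\Big)\frac{d_k(n)}{n^s},\qquad f(s):=\zeta^\ell(s)-S(s)^b.\]
For fixed real $z$, we abbreviate
\[J(z):=J\Big(\zeta,2k;\frac12+\frac zL\Big),\quad K(z):=J\Big(f,\frac2b;\frac12+\frac zL\Big),\quad V(z):=J\Big(S,2;\frac12+\frac zL\Big).\]

The family $S_z(s):=S(1/2+z/L+s)$ is a truncation of order $k$. By Lemma~\ref{lem:zeta},
\begin{equation}\label{eq:V}
V(z)=\big(a_k\rho(S_z)^2+o(1)\big)L^{k^2}.
\end{equation}
Changing $\lambda$ in $S_0$ amounts to replacing $T$ by a power of $T$, so $\gamma(S_0)$ is a constant multiple of $\lambda^{k^2}$. Hence $V(0)\ll\lambda^{k^2}L^{k^2}$ for large $T$, with an implied constant independent of $\lambda$. For $z>0$, it follows from \eqref{eq:cont} that $\rho(S_z)\to\rho(E_{k\delta_z})$ as $\lambda\to\infty$.

Fix $z>0$. We apply Lemma~\ref{lem:convex} to $\zeta$ between the lines $1/2\pm z/L$ and use \eqref{eq:fe}. This gives
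\begin{equation}\label{eq:J1}
J(0)\le\big(e^{kz}+o(1)\big)J(z).
\end{equation}
Applying the lemma between the lines $1/2$ and $2$, with $\theta=2z/(3L)$, we get
\begin{equation}\label{eq:J2}
J(z)\le(1+o(1))\max(J(0),1).
\end{equation}

On the line $\mre s=2$, we have $S(s)=\zeta^k(s)+O(T^{-\lambda/2})$, whence $J(f,2/b;2)\ll T^{-\lambda/b}$. On the critical line, $|f|^{2/b}\ll|\zeta|^{2k}+|S|^2$. A third application of Lemma~\ref{lem:convex}, followed by \eqref{eq:J1}, shows that
\begin{equation}\label{eq:K}
K(z)\ll e^{-2z\lambda/(3b)}\big(J(0)+V(0)+1\big)\ll e^{-2z\lambda/(3b)}\big(J(z)+\lambda^{k^2}L^{k^2}\big)
\end{equation}
for large $T$. The implied constants may depend on $z$ but not on $\lambda$.

Since $\big||\zeta|^k-|S|\big|\le|f|^{1/b}$, the triangle inequality gives
\begin{equation}\label{eq:tri}
\big|J(z)^{1/2}-V(z)^{1/2}\big|\le K(z)^{1/2}.
\end{equation}
For one sufficiently large $\lambda$, the estimates \eqref{eq:V}, \eqref{eq:K}, and \eqref{eq:tri} show that $J(z)\ll L^{k^2}$. We insert this bound in \eqref{eq:K}, return to \eqref{eq:tri}, and let first $T$ and then $\lambda$ tend to infinity. The result is
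\[J(z)\sim a_k\rho(E_{k\delta_z})^2L^{k^2}.\]
By \eqref{eq:rhoz}, \eqref{eq:J1}, and \eqref{eq:J2}, every limit point of $J(0)/L^{k^2}$ lies between $e^{-kz}a_kg_k$ and $e^{kz}a_kg_k$. As $z>0$ was arbitrary, $J(0)\sim a_kg_kL^{k^2}$.

It remains to remove the weight. Let $\mathcal M(X):=\int_0^X|\zeta(1/2+it)|^{2k}dt$, and fix a small $\varepsilon>0$. For large $T$, the weight $W$ lies between the indicator functions of $[(1+\varepsilon)T,(2-\varepsilon)T]$ and $[T,2T]$. Summing over dyadic intervals, we find that
\[\mathcal M(X)\ge(a_kg_k+o(1))X(\log X)^{k^2}.\]
Summing instead over adjacent intervals of the form $[(1+\varepsilon)T,(2-\varepsilon)T]$, we find that
\[\mathcal M(X)\le\Big(\frac{a_kg_k}{1-2\varepsilon}+o(1)\Big)X(\log X)^{k^2}.\]
Hence $\mathcal M(X)\sim a_kg_kX(\log X)^{k^2}$, and \eqref{eq:KS} follows because $TM_k(T)=\mathcal M(2T)-\mathcal M(T)$.
\end{proof}

\end{document}
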